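# Exact asymptotics for the filling volume of random cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manin determined, up to constant factors, the expected filling volume in three models of random $k$-cycles in dimension $n$. We prove that the normalized expectation converges in all three models, for all $k<n$, and we identify the limit. In the critical codimension two, the limit is given by a stochastic control problem. In particular, the least area spanned by a random $N$-step polygonal knot in the cube is $(c+o(1))\sqrt{N\log N}$.

## 1. Introduction

Fix $0\le k<n$ and put $d=n-k$. Let
$$a_N=\sqrt N\quad(d=1),\qquad a_N=\sqrt{N\log N}\quad(d=2),\qquad a_N=N^{1-1/d}\quad(d\ge3).$$
As in [M], the filling volume $FV(Z)$ is the infimum of the masses of real normal currents with boundary $Z$. Put $Q=[0,1]^n$. Manin considered three random cycles $Z_N$.

- **(A)** The sum of $N$ independent uniform oriented great $k$-spheres in $S^n$.
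- **(B)** The sum of $N$ independent oriented $k$-planes meeting $Q$, filled relative to $\partial Q$. The direction has a law $\Pi$ invariant under reversal of orientation. Given the direction, the position is uniform.
- **(C)** The linear image of a simplicial $k$-cycle $M_N$ whose vertices are sent to independent uniform points of $Q$. Here $M_N$ is a sum of $N$ distinct simplices, each with an orientation and each meeting at most $L$ others, with $L$ fixed. (Manin counts vertices; the two counts are comparable.)

### Previous results

Manin [M] proved that $c\,a_N\le \mathbb E\,FV(Z_N)\le C a_N$, with exponential concentration at scale $\sqrt N$. To my knowledge this is the best previous result for $k\ge1$. His method, slicing, loses constant factors.

The case $k=0$ is optimal matching, where more is known. The order for $n=2$ is due to Ajtai, Komlós and Tusnády [AKT]. For limits when $n\ge3$, see [DY, BB, GT, HW]. For $n=2$ and quadratic cost, the constant was found in [AST]. Recently Armegioiu, Goldman, Grotto and Trevisan [AGGT] obtained the limit on the flat 2-torus for every power cost, including the linear cost relevant here; see also [HWWM].

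The new results below are those with $k\ge1$. The proofs also cover $k=0$, for which I claim no priority.

### New results

**Theorem 1.** In each of (A), (B), (C), and for all $0\le k<n$, the limit
$$\lim_{N\to\infty}\mathbb E\,FV(Z_N)/a_N$$
exists in $(0,\infty)$. In (C) it depends only on $n$ and $k$, and not on $L$ or the complexes $M_N$. Moreover
$$\mathbb P\big(|FV(Z_N)-\mathbb E\,FV(Z_N)|\ge t\big)\le2e^{-ct^2/N}.$$
Hence, for $d\ge2$, $FV(Z_N)/a_N$ converges to the same constant in $L^2$.

For $d\ge2$ this follows from a general formula. For open $U\subset\mathbb R^n$, let $FV_U(Z)$ be the infimum of the mass in $U$ of a normal current $S$ with $\partial S=Z$ in $U$. We consider two classes of cycles $Z_N=\zeta_1+\dots+\zeta_N$.

- **(P)** The $\zeta_i$ are i.i.d. oriented affine $k$-planes, with law invariant under reversal of orientation. The set $U$ is bounded, and $\mathbb P(\operatorname{dist}(x,\zeta_1)<r)\le Cr^d$ for $x\in U$, $r>0$.
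- **(S)** The $\zeta_i$ are simplices as in (C), but the common law of the vertices may have any bounded, compactly supported density. Here $U=\mathbb R^n$.

In (S) with $k=0$, a cycle has equally many points of each sign. We pair opposite points and multiply each pair by an independent random sign, which does not change the law of $Z_N$. Thus in all cases the $\zeta_i$ have a common law, invariant under reversal.

Let $G$ be the compact set of unit simple $k$-vectors. For $\tau\in G$, let $P_\tau$ be the corresponding oriented subspace and $\tau^\perp$ its orthogonal complement. Define the *local direction measures* $\mu_x$ on $G$ by
$$\mathbb E\int_{\zeta_1\cap U}f(y,\tau_{\zeta_1})\,d\mathcal H^k(y)=\int_U\int_Gf(x,\tau)\,\mu_x(d\tau)\,dx .$$
By Lemma 4 below they exist and have uniformly bounded mass. They are even, that is, invariant under $\tau\mapsto-\tau$.

Suppose $d=2$, and let $\mu$ be a finite even measure on $G$. Let $\Sigma$ be the set of pairs $(\tau,\theta)$ with $\theta$ a unit vector in $\tau^\perp$. Give it the measure $\nu=\mu(d\tau)\,d\theta/2\pi$. Put $\eta=*(\theta\wedge\tau)$, so that $(\theta,\eta)$ is an orthonormal basis of $\tau^\perp$. Let $W$ be Gaussian white noise on $[0,1]\times\Sigma$ with intensity $dt\,d\nu$. Define
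$$\kappa(\mu)=\inf_u\ \mathbb E\left|\int_0^1\!\!\int_\Sigma\big(\eta+u_t(\tau,\theta)\,\theta\big)\,dW\right|,\tag{1}$$
where $u$ ranges over real, predictable, square-integrable controls.

Suppose $d\ge3$. Let $\mathcal Z_\mu$ be the sum of the planes $y+P_\tau$, $y\in\tau^\perp$, of a Poisson process with intensity $dy\,\mu(d\tau)$. We write $\mathbb B(x,r)$ for balls and $\mathbb B_R=\mathbb B(0,R)$.

**Theorem 2.** For $d\ge2$, in both (P) and (S),
$$\lim_{N\to\infty}\frac{\mathbb E\,FV_U(Z_N)}{a_N}=\int_U\gamma(\mu_x)\,dx,$$
where
$$\gamma(\mu)=\frac{\kappa(\mu)}{\sqrt{4\pi}}\quad(d=2),\qquad \gamma(\mu)=\lim_{R\to\infty}\frac{\mathbb E\,FV_{\mathbb B_R}(\mathcal Z_\mu)}{|\mathbb B_R|}\quad(d\ge3).$$
The function $\gamma$ is rotation invariant, homogeneous of degree $1-1/d$, and positive for $\mu\ne0$.

Let $\sigma$ be the uniform probability measure on $G$. For $d=2$ put $\kappa_n=\kappa(\sigma)$.

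**Theorem 3.** Let $d\ge2$.

1. The limit in (A) is $|S^n|^{1/d}|S^k|^{1-1/d}\gamma(\sigma)$.
2. The limit in (B) is $\gamma(\Pi/v)$, where $v(\tau)$ is the volume of the projection of $Q$ to $\tau^\perp$.
3. For polygons in $[0,1]^3$, the limit in (C) is $(4\pi)^{-1/2}\int_Q\kappa(\mu_x)\,dx$, where
$$\mu_x(d\tau)=\tfrac1{12}\big((l_++l_-)^4-l_+^4-l_-^4\big)\,d\tau .$$
Here $d\tau$ is area on $S^2$, and $l_\pm$ is the distance from $x$ to $\partial Q$ in direction $\pm\tau$.
4. Let $m_n$ be the mean length of a standard Gaussian vector in $\mathbb R^n$. For $n\ge3$,
$$\frac{\sqrt{n-2}}{n-1}\,m_n\le\kappa_n\le\frac{m_n}{\sqrt n}.$$

For example, $N$ random great circles in $S^3$ have filling area $(\pi\kappa_3+o(1))\sqrt{N\log N}$, and $2.50<\pi\kappa_3<2.90$. I do not have a closed form for $\kappa_n$, but the two bounds in part 4 have ratio $1-O(n^{-2})$.

For $d=2$, real and integral filling volumes agree [F]. Rounding corners and applying [HS] as in [M], part 3 therefore gives the exact asymptotic area of a minimal Seifert surface for Millett's random jump knots. For $d\ge3$ our results concern real fillings only.

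### Method

We write down an explicit filling that is linear in $Z_N$. We then build corrections to it, and approximate calibrations, out of finitely many linear statistics of $Z_N$. To evaluate these we need limit theorems only at a single point of space. This lets us handle long-range correlations, anisotropy and dependent simplices together.

Using logarithmic scale as martingale time goes back to [AKT]. Formula (1) generalizes the planar control problem of [AGGT], who also use martingale duality and a sharp truncation theorem. Their transfer to matching uses Fourier series, Gaussian replacement and Wiener chaos on the torus. Ours is different, and we use no result of [M] or [AGGT].

## 2. Linear statistics

In Sections 2–5 we work in (P) or (S) with $d\ge2$. Put $Z=Z_N$ and $r_N=N^{-1/d}$. In (P) let $D=U$. In (S) let $D$ be an open ball containing the closed 1-neighbourhood of the support of the vertex law. Constants $C$ do not depend on $N$, $r$ or $x\in D$.

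We identify multivectors and covectors by the Euclidean product, and write $\Lambda_j$ for the $j$-vectors. The Euclidean, mass and comass norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|^*$. On multivector fields, the exterior derivative and the boundary operator are
$$\mathbf d=\sum_i e_i\wedge\nabla_i,\qquad \partial=-\sum_i\iota_{e_i}\nabla_i .$$

Join $i\ne j$ by an edge if the simplices share a vertex, or are paired when $k=0$. In (P) there are no edges. This is a dependency graph of bounded degree: disjoint families of the $\zeta_i$ with no edge between them are independent. Let $H_i(x,r)$ be the event that $\zeta_i$ meets $\mathbb B(x,r)$.

**Lemma 4.** Uniformly in $x\in D$, $N$ and $i\ne j$,
$$\mathbb P(H_i(x,r))\le Cr^d,\qquad \mathbb P(\partial\zeta_i\text{ meets }\mathbb B(x,r))\le Cr^{d+1},$$
and $\mathbb P(H_i(x,r)\cap H_j(x,r))=o(r^d)$ as $r\to0$.

*Proof.* Only (S) with $k\ge1$ and $r<1$ needs proof. Take a grid of mesh comparable to $r$ in the simplex of barycentric coordinates $\lambda$. It has $O(r^{-k})$ points. If the simplex with vertices $X_v$ meets $\mathbb B(x,r)$, then $\sum\lambda_vX_v\in\mathbb B(x,Cr)$ for some grid point.

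Conditionally on all vertices except $X_w$, the point $\sum\lambda_vX_v$ has density at most $C\lambda_w^{-n}$. Choosing $w$ with $\lambda_w\ge1/(k+1)$ and summing over the grid gives the first bound. The same argument for facets gives the second.

For the third, let $w$ be a vertex of $\zeta_j$ that is not a vertex of $\zeta_i$, and let $\varepsilon=r^{d/(n+1)}\ge r$. The $O(\varepsilon r^{-k})$ grid points with $\lambda_w<\varepsilon$ contribute at most $C\varepsilon r^d$. The others contribute at most $C\varepsilon^{-n}r^d\,\mathbb P(H_i(x,r))\le C\varepsilon r^d$. ∎

A *kernel* is a function $\psi\in C_c^\infty(\mathbb R^n;\operatorname{Hom}(\Lambda_k,\mathsf E))$, where $\mathsf E$ is a finite-dimensional real vector space. Put $\psi_r=r^{-n}\psi(\cdot/r)$ and
$$\psi*\zeta(x)=\int_\zeta\psi(x-y)\tau_\zeta\,d\mathcal H^k(y).$$
The variable $\psi_r*\zeta_i(x)$ has mean zero, and
$$|\psi_r*\zeta_i(x)|\le Cr^{-d}\,\mathbf 1_{H_i(x,Cr)}.\tag{2}$$

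Colour the dependency graph with boundedly many colours and expand moments in each colour class. For centred variables $\xi_i=F(\zeta_i)$ this gives
$$\mathbb E\Big|\sum\xi_i\Big|^4\le C\big(N\,\mathbb E|\xi_1|^2\big)^2+CN\,\mathbb E|\xi_1|^4.\tag{3}$$
By (2), (3) and Lemma 4,
$$\mathbb E|\psi_r*Z(x)|\le CN\quad(r>0),\qquad \|\psi_r*Z(x)\|_{L^4(\mathbb P)}\le C\sqrt{Nr^{-d}}\quad(r\ge r_N).\tag{4}$$

**Lemma 5.** For almost every $x\in D$, every kernel $\psi$, and every continuous $g$ with $g(0)=0$,
$$\lim_{r\to0}r^{-d}\,\mathbb E\,g\big(r^d\psi_r*\zeta_1(x)\big)=\int_G\int_{\tau^\perp}g(\psi*P_\tau(y))\,dy\,\mu_x(d\tau).$$

*Proof.* Choose a continuous, compactly supported $\chi\ge0$ equal to 1 on a neighbourhood of $\operatorname{supp}\psi$. Set
$$\Theta(z,\tau)=\frac{\chi(z)\,g(\psi*P_\tau(z))}{\int_{P_\tau}\chi(z+w)\,dw},$$
with value 0 where the numerator vanishes. Elsewhere the denominator is bounded below, so $\Theta\in C_c(\mathbb R^n\times G)$. If $\partial\zeta_1$ misses $\mathbb B(x,Cr)$, then
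$$g\big(r^d\psi_r*\zeta_1(x)\big)=r^{-k}\int_{\zeta_1}\Theta\Big(\frac{x-y}r,\tau_{\zeta_1}\Big)\,d\mathcal H^k(y).$$
Both sides are always bounded. By Lemma 4, the expression under the limit therefore equals
$$\iint\Theta(z,\tau)\,\mu_{x-rz}(d\tau)\,dz+O(r).$$
Let $x$ be a Lebesgue point of $y\mapsto\int f\,d\mu_y$ for all $f$ in a countable dense subset of $C(G)$. Approximating $\Theta$ uniformly by sums of products shows that the limit is $\iint\Theta\,d\mu_x\,dz$. This is the stated value. ∎

### A linear filling

Fix a radial $\rho\in C_c^\infty(\mathbb B_1)$ with $\int\rho=1$ and $\hat\rho\ge0$, where $\hat\rho(\xi)=\int\rho(z)e^{-i\xi\cdot z}dz$. Define the kernel $h(z)\tau=-\rho(z)\,z\wedge\tau$.

We have $\frac{\partial}{\partial r}\rho_r=-\operatorname{div}((z\rho)_r)$ and $\partial Z=0$. Hence $\partial(h_r*Z)=-\frac{\partial}{\partial r}\rho_r*Z$, and
$$Z=\rho*Z+\partial T,\qquad T=\int_0^1h_r*Z\,dr.\tag{5}$$
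The integral converges in $L^1_{\rm loc}$.

The first term is negligible:
$$\mathbb E\,FV_U(\rho*Z)\le C\sqrt N=o(a_N).\tag{6}$$
Indeed, $\mathbb E|\rho*Z(x)|\le C\sqrt N$ on all of $\mathbb R^n$, because the summands are bounded and centred. In (S), the cycle $\rho*Z$ is supported in $D$ and we fill it by a cone. In (P), its Hodge dual $\omega$ is a closed $d$-form, and we use the primitive $\int_0^1t^{d-1}\iota_x\omega(tx)\,dt$.

For a field $A\in L^1(D;\Lambda_{k+1})$ define
$$\Gamma^+(A)=\inf_\beta\int_D\|A+\partial\beta\|,\qquad \Gamma^-(A)=\sup_{\|\mathbf d\alpha\|^*\le1}\int_D\langle A,\mathbf d\alpha\rangle,$$
where $\alpha$ and $\beta$ are smooth and compactly supported in $D$. Both functionals are Lipschitz on $L^1(D)$, and $0\le\Gamma^-\le\Gamma^+$. Moreover
$$\Gamma^-(T)\le FV_U(\partial T)\le\Gamma^+(T),\tag{7}$$
where in (S) we use that $T$ is supported in $D$. It remains to find the asymptotics of $\mathbb E\,\Gamma^\pm(T)$.

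## 3. From one-point limits to filling volumes

We first turn approximate calibrations into exact ones. The next lemma is a sharp truncation statement of the kind due to Müller [Mü]; see also [Ga]. We give a direct proof.

**Lemma 6.** Let $D'\Subset D$ be open and $0<\delta<1$. There is $K=K(\delta,D',D)$ such that, for all $A\in L^2(D;\Lambda_{k+1})$ and $\alpha\in C_c^\infty(D';\Lambda_k)$,
$$\int_D\langle A,\mathbf d\alpha\rangle\le(1+C_n\delta)\,\Gamma^-(A)+K\|A\|_{L^2}\|f\|_{L^2},\qquad f=(\|\mathbf d\alpha\|^*-1)_+ .$$

*Proof.* Let $O$ be the open set where the centred maximal function of $f$ exceeds $\delta^{n+1}$. Then $|O|\le C_\delta\|f\|_{L^2}^2$. Put $\varrho(x)=\delta\operatorname{dist}(x,O^c)$, so that $\varrho\le C|O|^{1/n}$.

If $\sup\varrho\ge\frac12\operatorname{dist}(D',D^c)$, then $\|f\|_{L^2}$ is bounded below. Hence $\|\mathbf d\alpha\|_{L^2}\le C(1+\|f\|_{L^2})\le K\|f\|_{L^2}$, and we are done.

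Otherwise put $\Psi_z(x)=x+\varrho(x)z$. Let $\tilde\alpha$ be the average of the pullbacks $\Psi_z^*\alpha$ over $z\in\mathbb B_1$. It has compact support in $D$. Lipschitz pullback commutes with $\mathbf d$ in the sense of distributions, so $\mathbf d\tilde\alpha$ is the average of $\Psi_z^*\mathbf d\alpha$.

Almost everywhere outside $O$ we have $\varrho=0$ and $\nabla\varrho=0$. There $\mathbf d\tilde\alpha=\mathbf d\alpha$, which has comass at most $1+\delta^{n+1}$.

For $x\in O$, let $y$ be a nearest point of $O^c$ and $t=|x-y|$. Since $\mathbb B(x,\delta t)\subset\mathbb B(y,2t)$, the average of $f$ on $\mathbb B(x,\varrho(x))$ is at most $2^n\delta$. Each $\Psi_z$ is $(1+\delta)$-Lipschitz. Therefore, almost everywhere,
$$\|\mathbf d\tilde\alpha\|^*\le(1+\delta)^{k+1}(1+2^n\delta),\qquad |\mathbf d\alpha-\mathbf d\tilde\alpha|\le C(1+f)\mathbf 1_O .$$
After mollifying $\tilde\alpha$, the first bound gives $\int\langle A,\mathbf d\tilde\alpha\rangle\le(1+C_n\delta)\Gamma^-(A)$. The second gives $\|\mathbf d\alpha-\mathbf d\tilde\alpha\|_{L^2}\le K\|f\|_{L^2}$. ∎

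Let $\mathcal K$ be the set of even measures on $G$ of mass at most $\operatorname{ess\,sup}_x\mu_x(G)$. It is compact and metrizable in the weak topology. By *$W_2$-convergence* we mean convergence in law together with convergence of second moments.

Suppose we are given a probability space for each $\mu\in\mathcal K$, with expectation $\mathbb E_\mu$. Suppose also that we have a formula $A$ and two families of formulas $\mathcal B,\mathcal V$. Each formula defines a square-integrable random $(k+1)$-vector for every $\mu$. We assume three properties.

**(T1)** For each $\mu$, the families $\mathcal B$ and $\mathcal V$ are linear spaces, and the mean-zero part of $L^2$ is the orthogonal sum $\overline{\mathcal B}\oplus\overline{\mathcal V}$. Some measure-preserving involution preserves $\mathcal B$ and sends $A$ to $-A$.

**(T2)** For $B\in\mathcal B$ and $V\in\mathcal V$, the law of $(A,B,V)$ is $W_2$-continuous in $\mu$.

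**(T3)** There are random smooth fields $A_N$ on $D$ and, for each $B\in\mathcal B$ and $V\in\mathcal V$, random smooth fields $\beta_N,\alpha_N$, such that:

- $\beta_N(x)$ and $\alpha_N(x)$ tend to 0 in $L^2(\mathbb P)$, uniformly in $x$;
- $(A_N,\partial\beta_N,\mathbf d\alpha_N)(x)$ is bounded in $L^2(\mathbb P)$, uniformly in $N$ and $x$;
- for almost every $x$, this triple $W_2$-converges to $(A,B,V)$ with $\mu=\mu_x$.

**Proposition 7.** Put $g(\mu)=\inf_{B\in\mathcal B}\mathbb E_\mu\|A+B\|$. Under (T1)–(T3),
$$\lim_{N\to\infty}\mathbb E\,\Gamma^\pm(A_N)=\int_Dg(\mu_x)\,dx .$$
Moreover, for each $\mu$ there is $Y$ with
$$Y\in\overline{\mathcal V},\qquad\|Y\|^*\le1\ \text{a.s.},\qquad\mathbb E_\mu\langle A,Y\rangle=g(\mu).\tag{8}$$

*Proof.* **Duality.** The Hahn–Banach theorem in $L^1$ gives $Y\perp\mathcal B$ with $\|Y\|^*\le1$ and $\mathbb E_\mu\langle A,Y\rangle=g(\mu)$. Replacing $Y$ by its odd part under the involution preserves these properties and makes its mean zero. Then $Y\in\overline{\mathcal V}$ by (T1), which proves (8). By (T2), $g$ is bounded and upper semicontinuous.

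**Gluing.** Let an open set $D'\subset D$ be partitioned into finitely many Borel sets $D_l$, with a formula $V^l\in\mathcal V$ assigned to each. Choose compact sets $K_l\subset D_l$ covering $D'$ up to measure $\varepsilon'$. Choose $\chi_l\in C_c^\infty(D';[0,1])$ with disjoint supports and $\chi_l=1$ on $K_l$. By (T3),
$$\mathbf d\sum_l\chi_l\alpha_N^l=\sum_l\chi_l\,\mathbf d\alpha_N^l+o(1)\quad\text{in }L^2(\mathbb P\times D).$$
The same holds for $\partial\sum\chi_l\beta_N^l$, given formulas $B^l\in\mathcal B$.

Each integrand below is continuous with at most quadratic growth. Its expected integral over $K_l$ converges, by (T3) and dominated convergence. The set $D'\setminus\bigcup K_l$ contributes $O(\varepsilon')$ in the limit, with a constant depending only on the finitely many formulas. We may take $\varepsilon'$ arbitrarily small.

**Upper bound.** Since $C(\mathcal K)$ is separable, there is a sequence $B^l$ with $g(\mu)=\inf_l\mathbb E_\mu\|A+B^l\|$ for all $\mu$. Partition $D$ according to which of $B^1,\dots,B^M$ is best for $\mu_x$. Gluing gives
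$$\limsup_N\mathbb E\,\Gamma^+(A_N)\le\int_D\min_{l\le M}\mathbb E_{\mu_x}\|A+B^l\|\,dx .$$
Let $M\to\infty$.

**Lower bound.** Fix $D'\Subset D$ and $\delta,\varepsilon\in(0,1)$. By (8), for each $\mu_0$ some $V\in\mathcal V$ satisfies
$$\mathbb E_\mu\langle A,V\rangle>g(\mu)-\varepsilon,\qquad\mathbb E_\mu(\|V\|^*-1)_+^2<\varepsilon$$
at $\mu=\mu_0$. By (T2) and upper semicontinuity of $g$, these inequalities persist near $\mu_0$. By compactness, finitely many $V$ suffice for all of $\mathcal K$.

Partition $D'$ accordingly and glue. We obtain random forms $\alpha_N\in C_c^\infty(D')$ with
$$\liminf_N\mathbb E\int\langle A_N,\mathbf d\alpha_N\rangle\ge\int_{D'}g(\mu_x)\,dx-2\varepsilon|D|,$$
$$\limsup_N\mathbb E\int(\|\mathbf d\alpha_N\|^*-1)_+^2\le2\varepsilon|D| .$$
Lemma 6 and the Cauchy–Schwarz inequality give
$$(1+C_n\delta)\liminf_N\mathbb E\,\Gamma^-(A_N)\ge\int_{D'}g(\mu_x)\,dx-C_{\delta,D'}\sqrt\varepsilon .$$
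The last constant does not depend on the chosen formulas. Let $\varepsilon\to0$, then $\delta\to0$, then $D'\uparrow D$. ∎

## 4. Proof of Theorem 2 for $d=2$

Here the mass and comass norms on $\Lambda_{n-1}$ are Euclidean.

### The limiting objects

Let $\mathcal P$ be the space of real polynomials $q(\tau,\theta)$ that are linear in $\tau$ and odd in $\theta$. For $1\le j\le m$ put
$$w_j^m(q)=\int_{(j-1)/m}^{j/m}\int_\Sigma q\,dW .$$
We use the $\sigma$-field generated by these variables. An *elementary integral* is a product $\Phi\cdot w_j^m(q)$, where $q\in\mathcal P\otimes\Lambda_{n-1}$ and $\Phi$ is a $C_b^\infty$ function of finitely many $w_i^m(q')$ with $i<j$ and $q'\in\mathcal P$.

Let $\mathcal B$ be spanned by the elementary integrals with $q=\iota_\theta p$, and $\mathcal V$ by those with $q=\theta\wedge p$. In both cases $p$ is a multivector-valued polynomial, linear in $\tau$ and even in $\theta$. Put $A=w_1^1(\theta\wedge\tau)$.

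Orthonormalizing $\mathcal P$ in $L^2(\nu)$ gives at most countably many independent Brownian motions that generate our $\sigma$-field. By Itô's representation theorem, the elementary integrals span a dense subspace of the mean-zero part of $L^2$. On $\Sigma$ we have
$$q=\iota_\theta(\theta\wedge q)+\theta\wedge\iota_\theta q,\qquad\langle\iota_\theta p,\theta\wedge p'\rangle=0 .$$
With Itô's isometry and the involution $W\mapsto-W$, this proves (T1). The covariances $\int qq'\,d\nu$ are continuous in $\mu$, which gives (T2).

### Realizing them in space

For an odd kernel $\psi$ and an even kernel $\phi$, define the real functions
$$s_\psi(\tau,\theta)=-i\int_0^\infty\hat\psi(r\theta)\tau\,dr,\qquad p_\phi(\tau,\theta)=\int_0^\infty r\,\hat\phi(r\theta)\tau\,dr .$$
Since $\hat h(\xi)\tau=-i\nabla\hat\rho(\xi)\wedge\tau$, we have $s_h=\theta\wedge\tau$. Also
$$s_{\mathbf d\phi}=\theta\wedge p_\phi,\qquad s_{\partial\phi}=-\iota_\theta p_\phi.\tag{9}$$
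For a multi-index $\mathbf a$, the transform of $\nabla^{\mathbf a}\rho$ at $r\theta$ is $(ir)^{|\mathbf a|}\theta^{\mathbf a}\hat\rho(r\theta)$. Recall that $\hat\rho$ is radial and nonnegative. Taking combinations of derivatives of $\rho$, we see that every $q$ above equals some $s_\psi$, and every $p$ above equals some $p_\phi$.

Put $b_N=\sqrt{N\log N/(4\pi)}$. Fix $m$, let $\ell_j=N^{-j/(2m)}$, and define
$$F_j\psi=b_N^{-1}\int_{\ell_j}^{\ell_{j-1}}\psi_r*Z\,dr,\qquad J_j\phi=b_N^{-1}\int_{\ell_j}^{\ell_{j-1}}r\,\phi_r*Z\,dr .$$
Then $\mathbf dJ_j\phi=F_j(\mathbf d\phi)$ and $\partial J_j\phi=F_j(\partial\phi)$.

We use the following consequence of [CS, Theorem 2.7]. Consider sums of $N$ centred variables $\xi_i$ with a dependency graph of bounded degree. If the variances of the sums converge and $N\max_i\mathbb E|\xi_i|^3\to0$, then the sums converge in law to the centred Gaussian with the limiting variance.

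**Lemma 8.** Uniformly in $x\in D$, with norms in $L^4(\mathbb P)$,
$$\|F_j\psi(x)\|_4\le C,\qquad\|\nabla F_j\psi(x)\|_4\le\frac C{\ell_j\sqrt{\log N}},\qquad\|J_j\phi(x)\|_4\le\frac{C\ell_{j-1}}{\sqrt{\log N}}.\tag{10}$$
For almost every $x$, any finite family of variables $F_j\psi(x)$ with odd kernels converges jointly in law to the family $w_j^m(s_\psi)$, with $\mu=\mu_x$.

*Proof.* Let $\xi_i=\int_{\ell_j}^{\ell_{j-1}}\psi_r*\zeta_i(x)\,dr$. By (2), $|\xi_i|\le C/\max(\operatorname{dist}(x,\zeta_i),r_N)$. Lemma 4 then gives
$$\mathbb E|\xi_i|^2\le C\log N,\qquad\mathbb E|\xi_i|^3\le C\sqrt N,\qquad\mathbb E|\xi_i|^4\le CN .$$
The first bound in (10) follows from (3). The other two follow by integrating (4), since $\nabla(\psi_r*Z)=r^{-1}(\nabla\psi)_r*Z$.

We have $Nb_N^{-3}\,\mathbb E|\xi_i|^3\to0$. By the central limit theorem above and the Cramér–Wold device, it remains to compute covariances. For odd scalar kernels $\psi,\psi'$ put
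$$c_{il}(r,\lambda)=\lambda r^2\,\mathbb E\big[\psi_r*\zeta_i(x)\ \psi'_{\lambda r}*\zeta_l(x)\big].$$
This vanishes unless $i=l$ or $i,l$ are neighbours. By (2) and Lemma 4,
$$|c_{il}(r,\lambda)|\le C\min(\lambda,\lambda^{-1}).\tag{11}$$

Fix $\lambda$ and let $r\to0$. By the last assertion of Lemma 4, $c_{il}\to0$ uniformly for $i\ne l$. Lemma 5, applied to the kernel $(\psi,\psi'_\lambda)$, and Plancherel's theorem on $\tau^\perp$ give
$$c_{ii}(r,\lambda)\to c(\lambda)=\frac\lambda{4\pi^2}\int_G\int_{\tau^\perp}\hat\psi(\xi)\tau\ \overline{\hat\psi'(\lambda\xi)\tau}\,d\xi\,\mu_x(d\tau).$$
In polar coordinates,
$$\int_0^\infty c(\lambda)\,\frac{d\lambda}\lambda=\frac1{2\pi}\int_\Sigma s_\psi s_{\psi'}\,d\nu .$$
The substitution $r=N^{-t/2}$ gives
$$\mathbb E[F_j\psi(x)\,F_{j'}\psi'(x)]=\frac{2\pi}N\sum_{i,l}\int_{(j-1)/m}^{j/m}\int_0^\infty c_{il}(r,\lambda)\,\mathbf 1_{\{\ell_{j'}\le\lambda r\le\ell_{j'-1}\}}\,\frac{d\lambda}\lambda\,dt .$$
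For fixed $\lambda$ and interior $t$, the indicator tends to $\delta_{jj'}$. By (11) and dominated convergence, the covariance tends to $\delta_{jj'}m^{-1}\int s_\psi s_{\psi'}\,d\nu$, as required. ∎

We now verify (T3) with
$$A_N=b_N^{-1}\int_{r_N}^1h_r*Z\,dr=\sum_jF_jh .$$
Consider $V=\Phi\cdot w_j^m(\theta\wedge p)$. Form a field $\Phi_N$ by replacing each argument $w_i^m(q')$ of $\Phi$ with $F_i\psi'$, where $s_{\psi'}=q'$. Choose $\phi$ with $p_\phi=p$, and put $\alpha_N=\Phi_N\,J_j\phi$. By (10), $\alpha_N(x)\to0$ in $L^2$, uniformly in $x$. Also
$$\mathbf d\alpha_N=\Phi_N\,F_j(\mathbf d\phi)+\nabla\Phi_N\wedge J_j\phi .$$

The field $\Phi_N$ involves only indices $i<j$, for which $\ell_i\ge\ell_{j-1}$. By (10) and Hölder's inequality, the last term is therefore $O(1/\log N)$ in $L^2(\mathbb P)$. The first term is bounded in $L^4$, and it converges in law to $V$ by Lemma 8 and (9).

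For $B=\Phi\cdot w_j^m(\iota_\theta p)$, the same argument applies to $\beta_N=-\Phi_NJ_j\phi$. We extend to finite sums by linearity. All these limits hold jointly with $A_N(x)\to A$: apply Lemma 8 with a common multiple of the integers $m$ involved. This proves (T3).

By (4), $\mathbb E\|T-b_NA_N\|_{L^1(D)}\le CNr_N=o(b_N)$. So (5)–(7) and Proposition 7 give
$$\mathbb E\,FV_U(Z)/b_N\to\int_Dg(\mu_x)\,dx .$$
In (S) we have $\mu_x=0$ outside $D$, so the integral may be taken over $U$.

### Identifying the constant

Apply the Hodge star. Then $A$ becomes $\iint\eta\,dW$, and each element of $\mathcal B$ becomes an integral $\iint u\theta\,dW$. Thus $\kappa\le g$.

Elements of $\mathcal V$ become integrals $\iint v\,dW$ with $v\perp\theta$. Hence the variable $Y$ of (8) is orthogonal to $\iint u\theta\,dW$ for every control $u$ allowed in (1). Pairing the integral in (1) with $Y$ gives $\kappa\ge g$.

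If $\mu\ne0$, let $t_*>0$ be the exit time of $\int_0^t\int_\Sigma\eta\,dW$ from the unit ball. Pairing the integral in (1) with the value of this martingale at time $\min(t_*,1)$ gives
$$\kappa(\mu)\ge\mu(G)\,\mathbb E\min(t_*,1)>0 .$$
Homogeneity and rotation invariance are clear from (1). ∎

## 5. Proof of Theorem 2 for $d\ge3$

We use a stationary cell problem, as in stochastic homogenization [JKO]. Write $\mathcal Z=\mathcal Z_\mu$, and use the $\sigma$-field generated by the variables $\psi*\mathcal Z(0)$. A *local field* is a field $f(x)=\Phi(\psi*\mathcal Z(x))$, where $\psi$ is a kernel and $\Phi\in C_b^\infty$. Sums and translates of local fields are local.

Let $\mathcal B$ consist of the variables $\partial f(0)$ for $\Lambda_{k+2}$-valued local fields $f$. Let $\mathcal V$ consist of the variables $\mathbf df(0)$ for $\Lambda_k$-valued ones. For $0<\varepsilon<1$ put
$$\psi^\varepsilon=\int_\varepsilon^{1/\varepsilon}h_r\,dr,\qquad A^\varepsilon=\psi^\varepsilon*\mathcal Z(0).$$
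We check the three properties for $A^\varepsilon$.

**(T1).** The involution is $\mathcal Z\mapsto-\mathcal Z$. Stationarity and integration by parts show that $\mathcal B$ and $\mathcal V$ have mean zero and are orthogonal.

Suppose $Y\in L^2$ has mean zero and is orthogonal to both. For a scalar local field $f$, the bounded smooth field $u(x)=\mathbb E[Yf(x)]$ satisfies $\mathbf du=0$ and $\partial u=0$. It is therefore harmonic, and constant by Liouville's theorem.

For some $R_1$, the value $f(x)$ depends only on the planes meeting $\mathbb B(x,R_1)$. Deleting the planes that meet both $\mathbb B(x,R_1)$ and $\mathbb B(y,R_1)$ makes $f(x)$ and $f(y)$ independent. Hence
$$|\operatorname{Cov}(f(x),f(y))|\le C\mu\{\tau:\operatorname{dist}(x-y,P_\tau)\le2R_1\}.$$
It follows that the average of $f$ over $\mathbb B_R$ has variance $O(R^{-d})$. Averaging $u$ over $\mathbb B_R$ and letting $R\to\infty$ gives $\mathbb E[Yf(0)]=0$. The variables $f(0)$ are dense in $L^2$, so $Y=0$.

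**(T2).** For a scalar kernel,
$$\mathbb E\,e^{i\psi*\mathcal Z(0)}=\exp\int_G\int_{\tau^\perp}\big(e^{i\psi*P_\tau(y)}-1\big)\,dy\,\mu(d\tau).\tag{12}$$
This is continuous in $\mu$, and the fourth moment of $\psi*\mathcal Z(0)$ is bounded on $\mathcal K$. Each triple $(A^\varepsilon,B,V)$ is a continuous function, of at most linear growth, of finitely many such variables. This gives (T2).

**(T3).** Put $S_N\psi=r_N^d\,\psi_{r_N}*Z$. By (4), $S_N\psi(x)$ is bounded in $L^4$. We claim that, for almost every $x$, it converges in law to $\psi*\mathcal Z_{\mu_x}(0)$.

It suffices to treat scalar $\psi$. Write $S_N\psi(x)=\sum\xi_j$ and $\Xi_j=\exp(i\sum_{l\le j}\xi_l)$. By Lemma 4, $\mathbb P(\xi_j\ne0)\le C/N$, and $\mathbb P(\xi_j\xi_l\ne0)=o(1/N)$ for $j\ne l$. Removing the neighbours of $j$ from $\Xi_{j-1}$ makes it independent of $\xi_j$. Therefore, uniformly in $j$,
$$\mathbb E\big[(e^{i\xi_j}-1)\,\Xi_{j-1}\big]=\mathbb E\big[e^{i\xi_j}-1\big]\,\mathbb E\,\Xi_{j-1}+o(1/N).$$
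Thus $\mathbb E\,\Xi_N=(\mathbb E\,e^{i\xi_1})^N+o(1)$. By Lemma 5 this tends to (12) with $\mu=\mu_x$, which proves the claim.

Now take $A_N=S_N\psi^\varepsilon$. For the local field $\Phi(\psi*\mathcal Z)$, take $r_N\Phi(S_N\psi)$ as $\alpha_N$ or $\beta_N$. It tends to zero uniformly, and its $i$th derivative is $\Phi'(S_N\psi)\,S_N(\nabla_i\psi)$. So the claim gives (T3).

**Removing $\varepsilon$.** The first and second moments of Poisson sums give $\mathbb E|h_r*\mathcal Z(0)|\le C\min(1,r^{-d/2})$. So $A^\varepsilon$ converges in $L^1$ to a limit $A$, with error $O(\sqrt\varepsilon)$ uniformly on $\mathcal K$. Likewise $a_NA_N=\int_{\varepsilon r_N}^{r_N/\varepsilon}h_r*Z\,dr$, and for large $N$, (4) gives
$$\mathbb E\|T-a_NA_N\|_{L^1(D)}\le C(\varepsilon+\varepsilon^{d/2-1})\,a_N .$$
Apply Proposition 7 and (5)–(7), and let $\varepsilon\to0$. This proves the limit formula of Theorem 2 with
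$$\gamma(\mu)=\inf_{B\in\mathcal B}\mathbb E_\mu\|A+B\| .$$

If $\gamma(\mu)=0$, the stationary field $A(x)=\int_0^\infty h_r*\mathcal Z(x)\,dr$ is almost surely an $L^1_{\rm loc}$ limit of boundaries, so $\partial A=0$. But
$$\partial A=\lim_{\varepsilon\to0}(\rho_\varepsilon-\rho_{1/\varepsilon})*\mathcal Z=\mathcal Z .$$
Hence $\mu=0$.

It remains to identify $\gamma$ with the Poisson limit. For $\mu\ne0$, choose $R_0$ so that the planes meeting $\mathbb B_{R_0}$ have total measure 1 under $dy\,\mu(d\tau)$. Sampling from this measure gives a model of type (P) with $U=\mathbb B_{R_0}$ and $\mu_x\equiv\mu$. Call it the *ball model* of $\mu$; it is defined for $d=2$ as well.

The restriction of $\mathcal Z$ to $\mathbb B_R$ is this model dilated by $t=R/R_0$, with a Poisson number of planes of mean $t^d$. Conditioning on that number gives
$$\mathbb E\,FV_{\mathbb B_R}(\mathcal Z)\sim t^{k+1}\,t^{d-1}\,|\mathbb B_{R_0}|\,\gamma(\mu)=|\mathbb B_R|\,\gamma(\mu).$$
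Homogeneity and rotation invariance follow by dilating and rotating $\mathcal Z$. ∎

## 6. Proofs of Theorems 3 and 1

### Proof of Theorem 3

**Part 1.** Let $\hat Z$ be the sum of the linear $(k+1)$-planes in $\mathbb R^{n+1}$ spanned by the great spheres, and let $U=\{1<|x|<2\}$. This is a model of type (P) with the same codimension $d$. We have
$$FV_U(\hat Z)=FV(Z)\int_1^2r^{k+1}\,dr .\tag{13}$$
Coning a filling of $Z$ gives "$\le$". Slicing a filling of $\hat Z$ by the spheres $|x|=r$ gives "$\ge$".

By symmetry, $\mu_x$ is a rotated copy of $|x|^{-d}\,|S^k|\,|S^n|^{-1}\hat\sigma$, where $\hat\sigma$ is the law of $\tau\wedge e_{n+1}$ under $\sigma$.

Let $Z'$ be the ball model of $\sigma$, on the ball $U'$. Taking products and slices gives $FV_{U'\times(0,1)}(Z'\times\mathbb R)=FV_{U'}(Z')$. Applying Theorem 2 to both sides shows that $\gamma(\hat\sigma)=\gamma(\sigma)$. By homogeneity,
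$$\int_U\gamma(\mu_x)\,dx=\gamma(\sigma)\Big(\frac{|S^k|}{|S^n|}\Big)^{1-1/d}|S^n|\int_1^2r^{n+1-d}\,dr .$$
Since $n+1-d=k+1$, the assertion follows from (13).

**Part 2.** This is (P) with $U=(0,1)^n$ and $\mu_x\equiv\Pi/v$.

**Part 3.** Nearest-point projection onto $Q$ is 1-Lipschitz, so filling volumes in $Q$ and in $\mathbb R^n$ agree. Thus (C) is a case of (S), for all $k$ and $n$.

In $\mathbb R^3$, parametrize a segment with a marked point $x$ by its endpoints $x-s\tau$ and $x+t\tau$. The product of Lebesgue measure on the endpoints and length on the segment becomes $(s+t)^2\,ds\,dt\,d\tau\,dx$. Integrating over $0<s<l_-$ and $0<t<l_+$ gives the stated $\mu_x$.

**Part 4.** Under $\nu$, the pair $(\theta,\eta)$ is a uniform orthonormal pair. The control $u=0$ gives a Gaussian vector with covariance $I/n$, which proves the upper bound.

For the lower bound, put $c=(n-2)/(n-1)^2$ and $f(t,x)=\mathbb E|x+\sqrt{ct}\,\mathsf g|$, with $\mathsf g$ a standard Gaussian vector. Then $f_t=\frac c2\Delta f$. For $t>0$, the Hessian of $f$ is a nonnegative mixture of the projections $\mathsf P_e=I-e\otimes e$, $|e|=1$.

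For every such $e$ and every function $u$ on $\Sigma$,
$$\int|\mathsf P_e(\eta+u\theta)|^2\,d\nu\ge\int\operatorname{dist}\big(\eta,\operatorname{span}(e,\theta)\big)^2\,d\nu=\frac{n-2}{n-1}=c\operatorname{tr}\mathsf P_e .$$
The first equality holds because, given $\theta$, the vector $\eta$ is uniform on the unit sphere of $\theta^\perp$.

Let $X_t$ be the integral in (1) up to time $t$. By Itô's formula and the last inequality, $f(1-t,X_t)$ is a submartingale. Hence $\mathbb E|X_1|\ge f(1,0)=\sqrt c\,m_n$. ∎

### Proof of Theorem 1

Each model has $O(N)$ independent inputs: spheres, planes or vertices. Changing one input changes $Z_N$ by a cycle of bounded filling volume. The tail bound is therefore McDiarmid's bounded differences inequality.

For $d\ge2$, the existence and positivity of the limits follow from Theorems 2 and 3. In (C), the measures $\mu_x$ depend only on the law of one simplex, so the limit depends only on $n$ and $k$.

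It remains to treat $d=1$, where fillings are functions, unique up to an additive constant.

In (A) and (B), the $i$th summand is the boundary of a function $f_i$ equal to $\pm\frac12$ on its two sides. So $FV(Z_N)=\min_c\|\sum f_i-c\|_{L^1}$. In (A) the sum is odd, so $c=0$ is optimal, and the limit is $|S^n|/\sqrt{2\pi}$. In (B), the central limit theorem in $L^2(Q)$ gives a Gaussian limit $\mathcal G$ for $N^{-1/2}\sum f_i$, with the covariance of $f_1$. Second moments are bounded, so the limit is $\mathbb E\min_c\|\mathcal G-c\|_{L^1}$. It is positive because $f_1$ is almost surely nonconstant.

In (C), the unique finite-mass filling takes at $x$ the value $\sum_{\Delta\in M_N}f_x(X_\Delta)$. Here $X_\Delta$ is the ordered vertex list of $\Delta$, and $f_x$ is the signed indicator at $x$ of the cone from 0 over the simplex. The function $f_x$ is bounded and alternating, so its average over any two variables vanishes. Following Hoeffding's decomposition, put
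$$f_x'(y_1,\dots,y_k)=\int_Qf_x(y_0,\dots,y_k)\,dy_0,\qquad f_x^\circ=f_x-\sum_{i=0}^k(-1)^if_x'(y_0,\dots,\widehat{y_i},\dots,y_k).$$
The subtracted term is a coboundary, so it sums to zero over the cycle $M_N$. We may therefore replace $f_x$ by $f_x^\circ$.

The average of $f_x^\circ$ over any one variable is zero. Hence the $N$ summands $f_x^\circ(X_\Delta)$ are centred and uncorrelated, with a common variance $s(x)^2$ that does not depend on $M_N$. They are bounded and have a dependency graph of bounded degree. The central limit theorem quoted in Section 4, uniform integrability and dominated convergence give
$$\mathbb E\,FV(Z_N)/\sqrt N\to\sqrt{2/\pi}\int_Qs(x)\,dx .$$
This is positive, since otherwise the filling, and hence $Z_N$, would vanish almost surely. ∎
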